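# Mapping class groups and Out(Fₙ) are equationally Noetherian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of every orientable surface of finite type is equationally Noetherian, as are $\operatorname{Aut}(F_n)$ and $\operatorname{Out}(F_n)$. The same holds for every finitely generated group of automorphisms of an algebraic variety in characteristic zero. One consequence is that the set of exponential growth rates of a mapping class group is well-ordered. The proof converts group equations into $p$-adic differential equations of infinite order and establishes a basis theorem for such equations.

## 1. Introduction

A group $\Gamma$ is *equationally Noetherian* if every system of equations in finitely many unknowns, with coefficients in $\Gamma$, has the same solutions in $\Gamma$ as some finite subsystem. This is the basic finiteness property behind limit groups and Makanin–Razborov diagrams. Groves [G1] asked which classes of groups can be understood through Sela's approach to $\operatorname{Hom}(G,\Gamma)$, and began extending it to relatively hyperbolic groups.

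### Previous results

The following groups are known to be equationally Noetherian:

- linear groups, by Hilbert's basis theorem (see [BMRe]);
- hyperbolic groups, by Sela [Se] and Reinfeldt–Weidmann [RW];
- toral relatively hyperbolic groups, by Groves [G1, G2];
- groups hyperbolic relative to equationally Noetherian groups, by Groves–Hull [GH];
- 3-manifold groups, by Groves–Hull–Liang [GHL];
- free-by-cyclic groups, by Kudlinska–Valiunas [KV];
- strictly acylindrical colorable hierarchically hyperbolic groups, by Ohana [Oh].

The hypothesis of [Oh] fails for mapping class groups. For these the property was known in the linear cases, such as genus two [BB]. A proof in general was announced in [GH] as work in preparation by Groves. To my knowledge it has not appeared, and Fujiwara's application to growth rates [Fu] remained conditional. I know of no such announcement for $\operatorname{Aut}(F_n)$ or $\operatorname{Out}(F_n)$, which are not linear for $n\ge3$ and $n\ge4$ respectively [FP].

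### New results

**Theorem A.** *The following groups are equationally Noetherian:*

1. *the mapping class group of any orientable surface of finite type;*
2. *$\operatorname{Aut}(F_n)$ and $\operatorname{Out}(F_n)$, for every $n$;*
3. *$\operatorname{Aut}(G)$, for every finitely generated group $G$ that is linear in characteristic zero.*

This follows from a general theorem. Here a *variety* is a reduced separated scheme of finite type over a field.

**Theorem B.** *The following groups are equationally Noetherian:*

1. *the automorphism group of the ring $\mathbb Z_p[[z_1,\dots,z_d]]$;*
2. *$\operatorname{Aut}(\mathcal X)$, for every reduced separated scheme $\mathcal X$ that is flat and of finite type over $\mathbb Z$;*
3. *every finitely generated group of automorphisms of a variety over a field of characteristic zero;*
4. *the group of formal diffeomorphisms in $d$ variables tangent to the identity, over a field of characteristic zero.*

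In (3), neither finite generation nor characteristic zero can be dropped (Section 6).

The main work is an analytic version of the Ritt–Raudenbush basis theorem for differential polynomials (see [Ko]). Let $k$ be a complete discretely valued field of characteristic zero with uniformizer $\varpi$. Let $K\supseteq k$ be a complete valued field with the same value group, equipped with commuting $k$-linear derivations $\partial_1,\dots,\partial_d$ such that
$$|\partial_i f|\le |f|\qquad(f\in K).$$
Put $\Omega=\{1,\dots,m\}\times\mathbb N^d$, and $|\nu|=|\alpha|$ for $\nu=(j,\alpha)$. For real $\sigma\ge1$, let $K\langle y\rangle_\sigma$ be the completion of $K[y_\nu:\nu\in\Omega]$ for the Gauss norm with $\|y_\nu\|=\sigma^{|\nu|}$. For $u$ in the closed unit ball of $K^m$, write $F[u]$ for the value of $F$ at $y_{j,\alpha}=\partial^\alpha u_j$.

**Theorem C.** *Let $\sigma>1$. Every set $\mathcal F\subseteq K\langle y\rangle_\sigma$ has a finite subset $\mathcal F_0$ such that the systems $\{F[u]=0\}_{F\in\mathcal F}$ and $\{F[u]=0\}_{F\in\mathcal F_0}$ have the same solutions in the closed unit ball of $K^m$.*

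**Corollary D.**

1. *Let $\Gamma$ be a group from Theorem A or B. Every $\Gamma$-limit group is fully residually $\Gamma$, and every sequence of epimorphisms of $\Gamma$-limit groups stabilizes. Every finitely generated group $G$ has finitely many $\Gamma$-limit quotients such that each homomorphism $G\to\Gamma$ factors through one of them.*
2. *Let $S$ have genus $g$, $n$ punctures and no boundary, with $3g-3+n\ge2$. The set of exponential growth rates of $\operatorname{Mod}(S)$ over all finite generating sets is well-ordered. In particular its infimum is attained. Each rate is attained by finitely many generating sets up to automorphism.*
3. *Suppose $N\lhd\Gamma$ is finitely generated, centreless and linear in characteristic zero, and $\Gamma/N$ is equationally Noetherian. Then $\Gamma$ is equationally Noetherian.*

Part (3) covers all iterated extensions of finitely generated nonabelian free groups and hyperbolic surface groups.

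### Method

A finite-index subgroup of $\operatorname{Out}(F_n)$ acts faithfully on a character variety. Restricting to $p$-adic polydiscs, a further finite-index subgroup acts by analytic maps close to the identity. This step comes from Bass–Lubotzky [BL] and Cantat–Xie [CX]. Taylor's formula then turns a word equation into an equation $F[u]=0$.

To prove Theorem C, we take $u$ in an ultrapower of $K$ and show that its jet is *tame*. This implies that any null sequence of analytic functions, evaluated at $u$, is dominated by finitely many of its terms. We consider all radii within which the jet has a tame approximation. Solving a maximal system of approximate differential relations produces a tame approximation better than all of these, which must therefore be exact.

Several ingredients have classical sources. Rankings of derivatives go back to Riquier, Janet and Ritt. Differentiating to lower a multiplicity is the idea of maximal contact in resolution of singularities. Dominant degrees along nested balls appear in [Ka] and [ADH]. Section 3 is a relative of the strong Noetherian property of [DD, CL]. The proof of Theorem C below is self-contained.

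## 2. Power series

A *Banach algebra* is a commutative $k$-algebra, complete for an ultrametric submultiplicative $k$-norm with $\|1\|=1$. A *morphism* is a contractive $k$-algebra homomorphism.

A *weighted set* is a finite or countable set $I$ with real weights $w_i>0$. For a Banach algebra $B$, put
$$B(I)=\{(b_i)\in B^I:\|b_i\|w_i\to0\},\qquad \|b\|=\max_i\|b_i\|w_i .$$
Two systems of weights are *equivalent* if their ratios are bounded above and below by positive reals.

Given at most countably many variables with positive real radii, let $B\langle y\rangle$ be the completed polynomial ring. A morphism $B\langle y\rangle\to C$ is given by a morphism $B\to C$ and by images of the variables of norm at most their radii. If $M$ is the weighted set of monomials, then $B\langle y\rangle(I)=B(M\times I)$. We identify a vector-valued series with its vector of coefficients.

An **operation** from $I$ to $J$ is a family of maps
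$$\Theta_B:\{b\in B(I):\|b\|\le1\}\longrightarrow B(J),$$
one for each Banach algebra $B$, that commutes with all morphisms. Sums, products and evaluation of series are examples. We use the following immediate observation repeatedly:

$(*)$ *If $\Theta$ is an operation from $I$ to $J$, then $B\mapsto\Theta_{B\langle y\rangle}$ is an operation from $M\times I$ to $M\times J$.*

### Division

Let $t=(t_1,\dots,t_n)$ have radii $1$. Order monomials by degree and then lexicographically. Call $G\in B\langle t\rangle$ *$\mu$-monic* if $G=t^\mu+A+S$, where $A$ is a combination of monomials smaller than $t^\mu$, $\|A\|\le1$ and $\|S\|\le|\varpi|$.

**Lemma 2.1.** *Fix $\mu_1,\dots,\mu_l$. For $\mu_j$-monic series $G_j$ and $\Phi\in B\langle t\rangle(I)$, one can write*
$$\Phi=\sum_jG_jQ_j+R,\qquad \|Q_j\|,\|R\|\le\|\Phi\|,$$
*where no monomial of $R$ is divisible by any $t^{\mu_j}$. The construction is $B$-linear in $\Phi$ and commutes with morphisms of $B$.*

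*Proof.* Put $L(t^\gamma)=t^{\gamma-\mu_j}G_j$ if $j$ is the first index with $t^{\mu_j}\mid t^\gamma$. Put $L(t^\gamma)=t^\gamma$ if there is no such index. Omitting the terms $S$ gives a unitriangular operator $L_0$ with entries of norm at most $1$, which is an isometric automorphism of the $B$-module $B\langle t\rangle$. Since $\|L-L_0\|\le|\varpi|$, so is $L$. Read off $Q_j$ and $R$ from $L^{-1}\Phi$. ∎

### Implicit functions

Order $\Omega$ by the lexicographic order of $(|\alpha|,j,\alpha)$, and write $(j,\alpha)+\beta=(j,\alpha+\beta)$. Each element has finitely many predecessors. If $\nu<\lambda$, then $|\nu|\le|\lambda|$ and $\nu+\beta<\lambda+\beta$.

Let $B\langle y\rangle_\sigma$ have variables $y_\nu$ of radii $\sigma^{|\nu|}$, where $\sigma\ge1$. Fix $q=|\varpi|^{1/2}$. Call $G\in B\langle y\rangle_\sigma$ **$\lambda$-regular** if
$$G=y_\lambda+A+S,\qquad \|A\|\le\sigma^{|\lambda|},\quad \|S\|\le q\sigma^{|\lambda|},$$
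where $A$ involves only variables $y_\nu$ with $\nu<\lambda$.

Suppose $B$ has $d$ commuting $k$-linear derivations of norm at most $\sigma$. They extend to *total derivatives* $D_i$ of $B\langle y\rangle_\sigma$ by $D_iy_\nu=y_{\nu+\mathbf e_i}$, and $\|D_i\|\le\sigma$. Differentiating the displayed decomposition shows that
$$G\text{ is }\lambda\text{-regular}\ \Longrightarrow\ D^\beta G\text{ is }(\lambda+\beta)\text{-regular}.\tag{1}$$

**Lemma 2.2.** *Let $\Lambda\subseteq\Omega$, and let $G_\mu\in B\langle y\rangle_\sigma$ be $\mu$-regular for each $\mu\in\Lambda$. Call a series* free *if it involves no $y_\mu$ with $\mu\in\Lambda$.*

*(a) There is a unique morphism $\pi$ from $B\langle y\rangle_\sigma$ to the algebra of free series that fixes free series and kills every $G_\mu$.*

*(b) Let $B',\sigma',G'_\mu,\pi'$ be other such data with the same $\Lambda$. Suppose a morphism $f:B\langle y\rangle_\sigma\to B'\langle y\rangle_{\sigma'}$ takes free series to free series, and each $G_\mu$ to a multiple of $G'_\mu$. Then $f\pi=\pi'f$.*

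*(c) If $\sigma=1$, then $\|(\pi y_\nu)(0)\|\le\sup_{\mu\in\Lambda}\|G_\mu(0)\|$ for all $\nu$.*

*Proof.* Write $G_\mu=y_\mu+A_\mu+S_\mu$. Let $\psi$ and $\psi_0$ be the endomorphisms that fix free series and send $y_\mu$ to $G_\mu$ and to $y_\mu+A_\mu$ respectively.

Recursion along the order defines a morphism $\chi$ that fixes free series and satisfies $\chi(y_\mu)=y_\mu-\chi(A_\mu)$. Then $\chi\psi_0=\mathrm{id}$. Since $\chi$ has the same triangular form, it too has a contractive left inverse. So $\psi_0$ is an isometric automorphism. Telescoping on monomials gives $\|\psi-\psi_0\|\le q<1$ as linear operators. Hence $\psi$ is an isometric automorphism.

Let $\kappa$ set the variables $y_\mu$, $\mu\in\Lambda$, equal to zero. Then $\pi=\kappa\psi^{-1}$ has the properties in (a). As $\psi$ is onto, the free series and the $G_\mu$ generate a dense subalgebra. This proves uniqueness and (b).

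For (c), put $F=\psi^{-1}y_\nu$, so that $\|F\|\le1$ and $(\pi y_\nu)(0)=F(0)$. Let $g$ be the point with coordinates $G_\mu(0)$ for $\mu\in\Lambda$ and $0$ elsewhere. Then $F(g)=(\psi F)(0)=0$, and $\|F(0)-F(g)\|\le\sup_\mu\|G_\mu(0)\|$. ∎

## 3. Tame classes

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and write ${}^*X$ for the ultrapower of $X$. Constructions on ultrapowers are performed termwise, and statements hold $\omega$-almost surely. A bound on an infinite family of coordinates is meant to hold for the whole family simultaneously.

Let $\mathbb K={}^*K$, with closed unit ball $\mathcal O$. Norms now take values in ${}^*\mathbb R$. The word *real* always means an ordinary real number. We write $x\lesssim y$ if $x\le Cy$ for some real $C>0$.

A **vector** is an element $v$ of ${}^*(K(I))$ for some weighted set $I$. It is *standard* if it lies in $K(I)$. Elements of $\mathbb K$ are vectors on a one-point set of weight $1$. Each $i\in I$ gives a coordinate $v_i\in\mathbb K$. A nonzero vector can have all these coordinates equal to zero, because its support can escape to infinity.

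Call $v$ **tight** if for every real $\varepsilon>0$ there is a finite set $I_0\subseteq I$ with
$$\|v|_{I\setminus I_0}\|\le\varepsilon\|v\| .$$
A nonzero tight vector has a *dominant coordinate*, meaning an $i\in I$ with $|v_i|w_i=\|v\|$.

**Definition 3.1.** A collection $E$ of vectors, on varying weighted sets, is a **tame class** if:

- (T1) every member of $E$ is tight;
- (T2) $E$ contains all standard vectors and is closed under concatenation of two vectors;
- (T3) if $v\in E$ and $\|v\|\le1$, then $\Theta(v)\in E$ for every operation $\Theta$ from its weighted set;
- (T4) if $v,v'\in E$ and $v_i\neq0$, then $v_i^{-1}v'\in E$.

It is **full** if it contains $\mathbb K$.

There is no set-theoretic difficulty here, since one may restrict to weighted subsets of $\mathbb N$ and Banach algebras of bounded cardinality. The standard vectors form a tame class.

Applying (T4) twice shows that a tame class $E$ is closed under multiplication by coordinates of its members. Any nonzero member can be scaled into the unit ball using a dominant coordinate and a standard power of $\varpi$. Hence $E$ is closed under natural $B$-multilinear maps, with no restriction on norms. Likewise, no bound is needed on an argument in which an operation is linear.

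In particular, membership in $E$ is unaffected by passing to equivalent weights. Being monic or regular says that $G-t^\mu$ or $G-y_\lambda$ lies in the unit ball for suitable equivalent weights. So (T3) applies to natural constructions whose inputs include finitely many monic or regular series, such as the division in Lemma 2.1.

**Lemma 3.2.** *Let $E$ be tame, let $\Phi\in{}^*(K\langle t_1,\dots,t_n\rangle(I))$ belong to $E$, and let $s\in\mathcal O^n$. Then $\Phi(s)$ is a finite sum $\sum_j b_jQ_j(s)$ with*
$$Q_j\in E,\qquad \|Q_j\|\lesssim1,\qquad b_j\in\mathbb K,\qquad |b_j|\lesssim\|\Phi(s)\| .$$

*Proof.* Put $R_0=\Phi$. Suppose $R_{l-1}\in E$ has been constructed and is nonzero. By tightness it has a scalar component $g_l\in{}^*(K\langle t\rangle)$ with $\|R_{l-1}\|\lesssim\|g_l\|$.

The series $g_l$ lies in $E$, so it is tight. Thus there is a largest monomial $t^{\mu_l}$ whose coefficient has absolute value $\|g_l\|$. As the valuation of $K$ is discrete, dividing $g_l$ by this coefficient gives a $\mu_l$-monic series in $E$. Lemma 2.1 gives
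$$R_{l-1}=\sum_{j\le l}g_jQ_{lj}+R_l$$
with $Q_{lj},R_l\in E$ and
$$\|R_l\|\le\|R_{l-1}\|,\qquad \|Q_{lj}\|\le\frac{\|R_{l-1}\|}{\|g_j\|}\le\frac{\|R_{j-1}\|}{\|g_j\|}\lesssim1 .$$
Induction on $l$ now gives $|g_l(s)|\lesssim\|R_{l-1}(s)\|\lesssim\|\Phi(s)\|$.

No $t^{\mu_l}$ is divisible by an earlier $t^{\mu_j}$. By Dickson's lemma, some $R_l$ is therefore zero. Sum the identities and take $b_j=g_j(s)$. ∎

**Proposition 3.3.** *Every tame class $E$ is contained in a full tame class.*

*Proof.* Let $E^+$ consist of all vectors $c\,\Phi(s)$, where $c\in\mathbb K$, $\Phi\in E$ is a series in finitely many variables of radius $1$, and $s$ is a tuple in $\mathcal O$. It contains $E$ and $\mathbb K$ and satisfies (T4). It satisfies (T2): to concatenate $c\Phi(s)$ and $c'\Phi'(s')$ with $c\neq0$ and $|c'|\le|c|$, use $c'/c$ as the value of one more variable.

Let $v\in E^+$. By Lemma 3.2, $v=\sum b_jQ_j(s)$ with $|b_j|\lesssim\|v\|$, where the $Q_j\in E$ are tight and $\|Q_j\|\lesssim1$. Hence $v$ is tight.

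Now suppose $\|v\|\le1$. After multiplication by a standard power of $\varpi$, the $b_j$ lie in $\mathcal O$ and can serve as values of new variables. Thus $v=\Psi_0(s')$ with $\Psi_0\in E$ and $\|\Psi_0\|\lesssim1$. By tightness, $\Psi_0$ has norm at most $1$ outside a finite set $I_0$ of components.

For $i\in I_0$, choose $c_i\in K$ of largest absolute value with $|c_i|w_i\le1$. Then $v_i/c_i\in\mathcal O$. Replace the $i$-th component of $\Psi_0$ by $c_i$ times a new variable, to be evaluated at $v_i/c_i$. This gives $v=\Psi(s'')$ with $\Psi\in E$ and $\|\Psi\|\le1$.

For any operation $\Theta$ we have $\Theta(v)=\Theta(\Psi)(s'')$, and $\Theta(\Psi)\in E$ by $(*)$. This proves (T3). ∎

## 4. Proof of Theorem C

Let $\Omega_\sigma$ be $\Omega$ with weights $\sigma^{-|\nu|}$. A *jet* is any element $b$ of ${}^*(\ell^\infty(\Omega,K))$, and $\|b\|_\infty$ is its supremum norm. No differential relations among its coordinates are required. A jet is a vector on $\Omega_\sigma$ for each real $\sigma>1$. Call it **tame** if some tame class contains all of these vectors.

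**Proposition 4.1.** *For every $u\in\mathcal O^m$, the jet $U=(\partial^\alpha u_j)_{j,\alpha}$ is tame.*

*Proof of Theorem C from Proposition 4.1.* If the theorem fails, we can choose $F_n\in\mathcal F$ and $u^{(n)}$ in the unit ball with
$$F_l[u^{(n)}]=0\quad(l<n),\qquad F_n[u^{(n)}]\ne0 .$$
Rescale so that $\|F_n\|\le|\varpi|^n$. Let $u\in\mathcal O^m$ be represented by $(u^{(n)})$. The vector $v=(F_l[u])_{l\in\mathbb N}$, with weights $1$, is obtained by an operation from $U$ and the standard vector $(F_l)_l$. So $v$ is tight. But $v\ne0$, while $v_l=0$ for each $l\in\mathbb N$. This is a contradiction. ∎

The rest of this section proves Proposition 4.1. Fix $u$.

### Step 1. Radii and germs

Put
$$\mathcal R=\{r\in|\mathbb K^\times| : \|U-b\|_\infty\lesssim r\text{ for some tame jet }b\}.$$
Taking $b=0$ shows that $1\in\mathcal R$. Also
$$r\in\mathcal R\ \Longrightarrow\ |\varpi|r\in\mathcal R.\tag{2}$$
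For $r\in\mathcal R$, let $c_r\in\varpi^{{}^*\mathbb Z}$ have absolute value $r$. It lies in ${}^*k$, so every $\partial_i$ kills it.

For $\sigma\ge1$, let $T_{r,\sigma}$ be ${}^*(K\langle y\rangle_\sigma)$, written in the variables $h_\nu=c_ry_\nu$. Its norm $\|\cdot\|_{r,\sigma}$ gives $h_\nu$ the radius $r\sigma^{|\nu|}$. We think of its elements as functions of the jet $U+h$.

For $r'\le r$ and $\sigma'\le\sigma$ there is an injective restriction morphism $T_{r,\sigma}\to T_{r',\sigma'}$ with $h_\nu\mapsto h_\nu$. It commutes with the $D_i$. A **germ** is an element of some $T_{r,\sigma}(I)={}^*(K\langle y\rangle_\sigma(I))$ with $r\in\mathcal R$ and $\sigma>1$, up to restriction.

A statement holds *for small $(r,\sigma)$* if there are $r_0\in\mathcal R$ and a real $\sigma_0>1$ such that it holds for all $r\in\mathcal R$ with $r\le r_0$ and all real $\sigma\in(1,\sigma_0]$.

### Step 2. Admissible germs

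We want to consider germs which, together with all their total derivatives, have tame expansions about every nearby tame point. Divided powers package all the derivatives into one vector.

For $\sigma>1$ and a Banach algebra $B$, let
$$P(B)=\Big\{\sum_{\alpha\in\mathbb N^d} b_\alpha \frac{X^\alpha}{\alpha!}:\ \|b_\alpha\|\sigma^{-|\alpha|}\to0\Big\},$$
with norm $\max_\alpha\|b_\alpha\|\sigma^{-|\alpha|}$. This is a Banach algebra, because binomial coefficients are integers. The derivations $\partial/\partial X_i$ have norm at most $\sigma$. Observation $(*)$ holds equally for $B\mapsto P(B)\langle y\rangle_\sigma$. The Taylor map
$$\tau:K\to P(K),\qquad \tau f=\sum_\alpha\partial^\alpha f\,\frac{X^\alpha}{\alpha!},$$
is a morphism commuting with the derivations, and $\|\tau f-f\|\le\sigma^{-1}|f|$.

An *$(r,\sigma)$-centre* is a vector $a$ on $\Omega_\sigma$ with $\|a-U\|\le r$. Put $a_j(X)=\sum_\alpha a_{j,\alpha}X^\alpha/\alpha!$, so that $\|a_j(X)-\tau u_j\|\le r$. Define
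$$\theta_a:T_{r,\sigma}\to{}^*(P(K)\langle y\rangle_\sigma)$$
by applying $\tau$ to coefficients and substituting
$$y_{j,\alpha}\longmapsto y_{j,\alpha}+c_r^{-1}\partial_X^\alpha\big(a_j(X)-\tau u_j\big).$$
The added term has norm at most $\sigma^{|\alpha|}$. So $\theta_a$ is termwise a morphism of Banach $k$-algebras, and it commutes with operations. Checking on generators shows that it commutes with total derivatives. It also takes $\lambda$-regular series to $\lambda$-regular series.

Call a germ $H$ **admissible** if the following holds for small $(r,\sigma)$:

> For every full tame class $E$ and every $(r,\sigma)$-centre $a\in E$, we have $\theta_aH\in E$.

**Lemma 4.2.**

*(a) Standard vectors, as constant germs, are admissible. Admissible germs are closed under concatenation, taking components, multiplication by admissible scalar germs or by elements of $\varpi^{{}^*\mathbb Z}$, and the derivatives $\partial/\partial h_\nu$.*

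*(b) If $H$ is admissible and $\|H\|_{r,\sigma}\le1$ for small $(r,\sigma)$, then $\Theta(H)$ is admissible for every operation $\Theta$.*

*(c) Let $S$ be an admissible scalar germ with $S(0)\neq0$ and $\|S-S(0)\|_{r,\sigma}\le|\varpi||S(0)|$ for small $(r,\sigma)$. Then $1/S$ is admissible.*

*(d) For each $\sigma_1>1$, the germ $Z=(U_\nu+h_\nu)_\nu$, indexed by $\Omega_{\sigma_1}$, is admissible.*

*(e) An admissible germ, written in the variables $y=h/c_r$, is tight for small $(r,\sigma)$.*

*Proof.* In (a)–(d), let $E$ and $a$ be as in the definition.

(a) If $v$ is standard, so is $\theta_av=\tau v$. The map $\theta_a$ commutes with the listed constructions, where $\partial/\partial h_\nu=c_r^{-1}\partial/\partial y_\nu$. Each of them preserves $E$.

(b) Naturality shows that $\Theta(H)$ is a well-defined germ and that $\theta_a\Theta(H)=\Theta(\theta_aH)$. This lies in $E$ by $(*)$.

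(c) Put $f=S(0)$. Then $f^{-1}\theta_aS=1-W$, where $W\in E$ because $E$ is full, and $\|W\|\le\max(|\varpi|,\sigma^{-1})<1$. The geometric series on the ball of this real radius is an operation. So $\theta_a(1/S)=f^{-1}\sum_nW^n\in E$.

(d) For $\sigma<\sigma_1$ we have $Z\in T_{r,\sigma}(\Omega_{\sigma_1})$ and
$$\theta_aZ=(\partial_X^\alpha a_j(X))_{j,\alpha}+c_r(y_{j,\alpha})_{j,\alpha}.$$
The first summand comes from $a$ by a linear operation, since $\|\partial_X^\alpha a_j\|\sigma_1^{-|\alpha|}\le(\sigma/\sigma_1)^{|\alpha|}\|a\|$. The second is a scalar multiple of a standard vector.

(e) Choose a tame jet $b$ and a real $C$ with $\|U-b\|_\infty\le Cr$. By Proposition 3.3, some full tame class $E$ contains $b$ as a vector on $\Omega_\sigma$. Replace $b_\nu$ by $U_\nu$ for the finitely many $\nu$ with $C\sigma^{-|\nu|}>1$. This gives an $(r,\sigma)$-centre $a\in E$.

Setting $X=0$ in $\theta_aH$ shows that the translate of $H$ by $y\mapsto y+(a-U)/c_r$ lies in $E$. So this translate is tight. A series is tight exactly when it can be approximated, to any real relative error, within the space of polynomials of some bounded degree in finitely many given variables and components. The translation is an isometric automorphism preserving each such space. Hence $H$ is tight. ∎

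### Step 3. Lowering the multiplicity

Call a scalar germ $G$ *$\lambda$-regular* if there are $r_0\in\mathcal R$ and $\sigma_0>1$ with the following property. For all $r\in\mathcal R$ with $r\le r_0$, and all $\sigma\in[1,\sigma_0]$, the series $G/c_r$ is $\lambda$-regular in the variables $y=h/c_r$. Note that $\sigma=1$ is included.

Let $\Lambda$ be the union of the sets $\lambda+\mathbb N^d$, over all $\lambda$ for which an admissible $\lambda$-regular germ exists. A germ is *free* if it involves no $h_\mu$ with $\mu\in\Lambda$.

**Lemma 4.3.** *If $H$ is admissible and free, then for every real $\varepsilon>0$,*
$$\|H-H(0)\|_{r,\sigma}\le\varepsilon\|H(0)\|\quad\text{for small }(r,\sigma).$$

*Proof.* Assume $H\ne0$. By Lemma 4.2(e), fix $\sigma_0>1$ such that $H$ is tight at $(r,\sigma_0)$ for all small $r\in\mathcal R$. Write $\|\cdot\|_r=\|\cdot\|_{r,\sigma_0}$, and let $H^{(n)}$ be the part of $H$ of degree $n$ in $h$.

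*The dominant degree.* By tightness there is a least $n=e(r)\in\mathbb N$ with $\|H^{(n)}\|_r=\|H\|_r$. For this $n$ and for $r'\le r$,
$$\|H^{(>n)}\|_{r'}\le(r'/r)^{n+1}\|H\|_r=(r'/r)\|H^{(n)}\|_{r'} .$$
So $e(r)$ does not increase as $r$ decreases. It therefore has a constant value $e$ for all $r\in\mathcal R$ below some $r_1\in\mathcal R$, and then $\|H^{(>e)}\|_r\le(r/r_1)\|H^{(e)}\|_r$.

For $n<e$, compare $H^{(n)}$ and $H^{(e)}$ at the radius $|\varpi|^Nr$, which lies in $\mathcal R$ by (2). This gives $\|H^{(n)}\|_r\le|\varpi|^N\|H^{(e)}\|_r$ for every $N\in\mathbb N$. Thus, for each real $\varepsilon>0$,
$$\|H-H^{(e)}\|_r\le\varepsilon\|H^{(e)}\|_r\quad\text{for small }r\in\mathcal R.\tag{3}$$
If $e=0$, we are done. Suppose $e\ge1$. We will construct an admissible $\lambda$-regular germ with $\lambda\notin\Lambda$, which is impossible.

*Reduction to degree one.* By tightness, $\|H^{(e)}\|_r$ is attained at some monomial $h^\gamma$ in some component $H_i$. By homogeneity the same choice works for every $r$. Write $h^\gamma=h^{\gamma'}h_\rho$ and put
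$$G=(\partial/\partial h)^{\gamma'}H_i,\qquad G^{(1)}=\sum_\nu g_\nu h_\nu .$$
The germ $G$ is admissible and free. The coefficient $g_\rho$ is $\gamma!$ times the chosen coefficient of $H$. Since $k$ has characteristic zero, $|\gamma!|$ is a positive real. Hence $r^{1-e}\|H^{(e)}\|_r$ is a fixed positive real multiple of $|g_\rho|r$.

The map $F\mapsto(\partial/\partial h)^{\gamma'}F_i$ has norm at most $w_i^{-1}r^{1-e}$. By (3), there is therefore a real $C$ such that, for each real $\varepsilon>0$ and all small $r$,
$$\|G^{(1)}\|_r\le C|g_\rho|r,\qquad \|G-G^{(1)}\|_r\le C\varepsilon|g_\rho|r .$$
Multiply $G$ by an element of $\varpi^{{}^*\mathbb Z}$ so that $\sup_\nu|g_\nu|=1$, the supremum being taken termwise. Then
$$\sup_\nu|g_\nu|\sigma_0^{|\nu|}\le C,\qquad \|G-G^{(1)}\|_r\le|\varpi|r\quad\text{for small }r.\tag{4}$$

*Regularity.* By (4), the indices with $|g_\nu|=1$ lie in a fixed finite set. Let $\lambda$ be the largest of them. Since $G$ is free, $\lambda\notin\Lambda$. For $\nu>\lambda$ we have $|g_\nu|\le|\varpi|$. If $\sigma=\sigma_0^\xi$ with $\xi\ge0$ sufficiently small, it follows that
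$$|g_\nu|\sigma^{|\nu|}=|g_\nu|^{1-\xi}\big(|g_\nu|\sigma_0^{|\nu|}\big)^\xi\le|\varpi|^{1-\xi}C^\xi\le q\qquad(\nu>\lambda).$$
For $\nu<\lambda$ we have $|g_\nu|\sigma^{|\nu|}\le\sigma^{|\lambda|}$. Together with (4), this shows that $G/g_\lambda$ is $\lambda$-regular.

We do not know that the constant $g_\lambda$ is admissible, so we divide by $S=\partial G/\partial h_\lambda$ instead. We have $S(0)=g_\lambda$, and (4) gives $\|S-g_\lambda\|_r\le|\varpi|$. By Lemma 4.2, $G/S$ is admissible. For the above $r$ and $\sigma$,
$$\|G/S-G/g_\lambda\|_{r,\sigma}\le|\varpi|\,r\sigma^{|\lambda|}.$$
So $G/S$ is also $\lambda$-regular. This contradicts $\lambda\notin\Lambda$. ∎

**Lemma 4.4.** *The collection $E'=\{H(0):H\text{ admissible and free}\}$ is a tame class.*

*Proof.* By Lemma 4.3, $\|H\|_{r,\sigma}=\|H(0)\|$ for small $(r,\sigma)$. So tightness of $H$ implies tightness of $H(0)$, which gives (T1). Lemma 4.2(a) gives (T2).

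If $\|H(0)\|\le1$, then $\|H\|_{r,\sigma}\le1$ for small $(r,\sigma)$, so $\Theta(H)$ is admissible. By naturality it is free and has value $\Theta(H(0))$ at $0$. This gives (T3).

If $H_i(0)\ne0$, apply Lemma 4.3 to the scalar germ $H_i$. By Lemma 4.2(c), $1/H_i$ is admissible, and it is free. This gives (T4). ∎

### Step 4. A better approximation

By Dickson's lemma there are finitely many admissible germs $F_1,\dots,F_n$, with $F_l$ being $\lambda_l$-regular, such that $\Lambda=\bigcup_l(\lambda_l+\mathbb N^d)$. Put
$$\eta=\max_l|F_l(0)|,$$
with $\eta=0$ if $\Lambda$ is empty. Regularity at $\sigma=1$ gives $|F_l(0)|\le r$ for all small $r\in\mathcal R$. Therefore
$$\eta\le r\quad\text{for every }r\in\mathcal R.\tag{5}$$

For each $\mu\in\Lambda$, fix an expression $\mu=\lambda_l+\beta$ and put $G_\mu=D^\beta F_l$. By (1), Lemma 2.2 applies termwise to the family $G_\mu/c_r$. It gives a retraction $\pi$ of $T_{r,\sigma}$ onto its free series, for small $(r,\sigma)$ and also for small $r$ with $\sigma=1$. By Lemma 2.2(b), these retractions commute with restriction. So $\pi$ acts on germs, componentwise.

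**Lemma 4.5.** *If $H$ is admissible, so is $\pi H$.*

*Proof.* Take $(r,\sigma)$ small enough for $H,F_1,\dots,F_n$. Let $E$ be a full tame class containing an $(r,\sigma)$-centre $a$. The series $\theta_a(F_l/c_r)$ lie in $E$ and are $\lambda_l$-regular over $P(K)$. Let $\pi^a$ be the retraction defined by their total derivatives, using the same expressions $\mu=\lambda_l+\beta$.

The map $\theta_a$ commutes with total derivatives and preserves free series. So Lemma 2.2(b) gives
$$\theta_a(\pi H)=\pi^a(\theta_aH).$$
For any Banach algebra $B$, consider the rule that takes $n$ regular series over $P(B)$, forms the retraction defined by their total derivatives, and applies it to one further series. This rule is natural in $B$ by Lemma 2.2(b), and it is linear in the last argument. It therefore preserves $E$, so $\pi^a(\theta_aH)\in E$. ∎

*End of the proof of Proposition 4.1.* Define a jet $b$ by
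$$b_\nu=U_\nu+(\pi h_\nu)(0).$$
For every $\sigma_1>1$, the corresponding vector on $\Omega_{\sigma_1}$ is $(\pi Z)(0)$. It lies in $E'$ by Lemmas 4.2(d) and 4.5. So $b$ is tame by Lemma 4.4.

We have $G_\mu(0)=\partial^\beta(F_l(0))$. The derivations are contractive, so $\sup_\mu|G_\mu(0)|\le\eta$. Lemma 2.2(c), rescaled by $c_r$, gives
$$\|U-b\|_\infty\le\eta .$$
If $\eta\ne0$, then $\eta\in\mathcal R$ by the definition of $\mathcal R$. Then $|\varpi|\eta\in\mathcal R$ by (2), contradicting (5). Hence $\eta=0$, and $U=b$ is tame. ∎

## 5. Applications to groups

Equational Noetherianity passes to subgroups and finite direct products. It also passes from a finite-index subgroup to the whole group [BMRo].

Let $O$ be the valuation ring of $k$, and let $O\langle x\rangle$ be the unit ball of $k\langle x_1,\dots,x_d\rangle$ with radii $1$. Choose $\delta\in k^\times$ with $|\delta^n/n!|\le|\varpi|^n$ for all $n$. We can take $\delta=p^2$ for $k=\mathbb Q_p$, and $\delta=t$ for $k=L((t))$ with $L$ of characteristic zero. The set
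$$\mathcal D=\{x+\delta u(x):u\in O\langle x\rangle^d\}$$
is a monoid under composition.

**Proposition 5.1.** *Every subgroup $\Gamma$ of $\mathcal D$ is equationally Noetherian.*

*Proof.* Let $K$ be the completion of the fraction field of $k\langle x\rangle$ for the Gauss norm. It has the same value group as $k$. By the quotient rule, the derivations $\partial/\partial x_i$ extend contractively to $K$.

Taylor's formula gives $(x+\delta u)\circ(x+\delta v)=x+\delta(u\star v)$, where
$$u\star v=v+\sum_{\alpha\in\mathbb N^d}\frac{\delta^{|\alpha|}}{\alpha!}\,v^\alpha\,\partial^\alpha u .$$
Fix $1<\sigma<|\varpi|^{-1}$. With $D_i$ in place of $\partial_i$, the same formula defines a binary law on $d$-tuples in the unit ball of $K\langle y\rangle_\sigma$, because the term indexed by $\alpha$ has norm at most $(|\varpi|\sigma)^{|\alpha|}$. Evaluation $F\mapsto F[u]$ commutes with the derivations, and hence with $\star$.

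Let $w$ be a word in $X_1^{\pm1},\dots,X_n^{\pm1}$ and elements of $\Gamma$. Take $m=2nd$, and assign a separate $d$-tuple of variables $y_{j,0}$ to each of the $2n$ letters $X_i^{\pm1}$. Assign the constant tuple $v$ to a coefficient $x+\delta v$. Multiplying with $\star$, in any fixed bracketing, gives $F_w\in K\langle y\rangle_\sigma^{\,d}$.

For $g_1,\dots,g_n\in\Gamma$, let $u\in O\langle x\rangle^m$ list the tuples $(g_i^{\pm1}-x)/\delta$. Then
$$w(g_1,\dots,g_n)=x+\delta F_w[u].$$
Given a system of words, apply Theorem C to the components of all the $F_w$. ∎

### Proof of Theorem B

**(1)** Every automorphism of $\mathbb Z_p[[z]]$ preserves the maximal ideal $\mathfrak m=(p,z)$. So it is continuous and $\mathbb Z_p$-linear, and is given by a substitution $z\mapsto g(z)$. The automorphisms acting trivially on the finite ring $\mathbb Z_p[[z]]/\mathfrak m^3$ form a subgroup of finite index. For these,
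$$p^{-1}g(px)\in x+p^2\,\mathbb Z_p\langle x\rangle^d .$$
The map $g\mapsto p^{-1}g(px)$ is injective and respects composition of tuples. Since a group is isomorphic to its opposite, this subgroup embeds in $\mathcal D$. Apply Proposition 5.1.

**(2)** A finite-index subgroup of $\operatorname{Aut}(\mathcal X)$ preserves every irreducible component, and embeds in the product of their automorphism groups. We may therefore assume that $\mathcal X$ is integral, with function field of characteristic zero.

The locus where $\mathcal X$ is smooth over $\mathbb Z$ is open and has nonempty generic fibre. So it has a point over a number field. Reducing at a suitable prime of degree one gives a smooth $\mathbb F_p$-point $P$. The completed local ring at $P$ is isomorphic to $\mathbb Z_p[[z_1,\dots,z_d]]$.

The stabilizer of $P$ has finite index, because $\mathcal X(\mathbb F_p)$ is finite. It acts faithfully on the local ring, because $\mathcal X$ is integral and separated. By Krull's intersection theorem it acts faithfully on the completion. Apply (1).

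**(3)** Let $X$ be a variety over $L$, and let $\Gamma\le\operatorname{Aut}_L(X)$ be finitely generated. By spreading out and generic flatness, $X$ has a separated flat model $\mathcal X$ of finite type over a finitely generated subring $R\subseteq L$, to which the generators of $\Gamma$ extend as automorphisms.

For an affine open $\operatorname{Spec}A\subseteq\mathcal X$, flatness makes $A\to A\otimes_RL$ injective. Hence $\mathcal X$ is reduced and flat over $\mathbb Z$, and $\operatorname{Aut}_R(\mathcal X)\to\operatorname{Aut}_L(X)$ is injective. So $\Gamma$ embeds in $\operatorname{Aut}(\mathcal X)$. Apply (2).

**(4)** Over the field $L$, the map $f\mapsto t^{-1}f(tx)$ embeds this group in $\mathcal D$, with $k=L((t))$ and $\delta=t$. ∎

### Proof of Theorem A

By Theorem B(2), $\operatorname{Aut}(A)$ is equationally Noetherian whenever $A$ is a finitely generated ring of complex-valued functions on a set. Indeed, such a ring is reduced and torsion-free.

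*Automorphism groups.* A finitely generated linear group $G$ in characteristic zero has a faithful representation $\rho_0:G\to\mathrm{GL}_N(\mathbb C)$. Let $A$ be the ring of functions on $\operatorname{Hom}(G,\mathrm{GL}_N(\mathbb C))$ generated by the entries $\rho\mapsto\rho(g)_{ij}$. The entries of the generators of $G$ and their inverses generate $A$. The group $\operatorname{Aut}(G)$ acts faithfully on $A$, since $\rho_0\circ\varphi=\rho_0$ forces $\varphi=1$. This proves (3), and includes $\operatorname{Aut}(F_n)$.

*Outer automorphism groups.* Let $G=\pi_1\Sigma$, where $\Sigma$ is an orientable complete hyperbolic surface of finite area. This includes $F_n$ for $n\ge2$, and $\operatorname{Out}(F_1)$ is finite. Let $A$ be the ring of functions on $\operatorname{Hom}(G,\mathrm{SL}_2(\mathbb C))$ generated by the traces $\rho\mapsto\operatorname{tr}\rho(g)$. It is finitely generated [CS, Proposition 1.4.1], and $\operatorname{Out}(G)$ acts on it.

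The kernel of this action is finite. To see this, lift the holonomy of $\Sigma$ to $\rho_0:G\to\mathrm{SL}_2(\mathbb R)$ [Cu]. Suppose $\varphi$ acts trivially on $A$. Then $\rho_0\circ\varphi$ and $\rho_0$ are irreducible with the same character, so they are conjugate [CS, Proposition 1.5.2]. The conjugating matrix normalizes $\rho_0(G)$. It therefore preserves the limit circle and the hyperbolic plane that this circle bounds in $\mathbb H^3$. So the outer class of $\varphi$ is induced by an element of the finite group $\operatorname{Isom}(\Sigma)$.

The group $\operatorname{Out}(G)$ is residually finite [Gr]. Hence it has a finite-index subgroup that embeds in $\operatorname{Aut}(A)$, and it is equationally Noetherian. This completes (2).

*Mapping class groups.* Suppose $S$ has no boundary. If $\chi(S)<0$, then $\operatorname{Mod}(S)$ embeds in $\operatorname{Out}(\pi_1S)$ [FM, Theorems 8.1 and 8.8], which was just treated. Otherwise $\operatorname{Mod}(S)$ is finite or $\mathrm{SL}_2(\mathbb Z)$.

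The mapping class group of the closed annulus is $\mathbb Z$. For any other $S$ with boundary, glue a one-holed torus to each boundary component. Then $\operatorname{Mod}(S)$ embeds in the mapping class group of the resulting surface [FM, Theorem 3.18]. This proves (1). ∎

### Proof of Corollary D

(1) These statements hold for every equationally Noetherian group; see [BMRe], [OH] and [GH, §3].

(2) Fujiwara [Fu] proves these conclusions for any equationally Noetherian group with a non-elementary acylindrical action on a hyperbolic space, under one further hypothesis. There must be an $M$ such that, for every finite generating set, some element of word length at most $M$ is loxodromic. The curve graph of $S$ is hyperbolic, and the action of $\operatorname{Mod}(S)$ on it is non-elementary and acylindrical [MM, Bo]. The constant $M$ is provided by Mangahas [Ma]. Theorem A supplies the remaining hypothesis.

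(3) Since $N$ is centreless, $\Gamma$ embeds in $\operatorname{Aut}(N)\times\Gamma/N$. Apply Theorem A(3). ∎

## 6. Sharpness of Theorem B(3)

*Finite generation is needed.* In $\operatorname{Aut}(\mathbb A^2_{\mathbb C})$, let $s_n(x,y)=(\zeta_nx,y)$, where $\zeta_n$ is a primitive $2^n$-th root of unity. The map $(x,y)\mapsto(x,y+x^{2^n})$ commutes with $s_1,\dots,s_n$ but not with $s_{n+1}$. So the system $\{[X,s_n]=1\}_n$ is equivalent to no finite subsystem.

*Characteristic zero is needed.* Let $\Gamma\le\operatorname{Aut}(\mathbb A^4_{\mathbb F_p})$ be generated by the coordinate permutations and the maps $x_1\mapsto x_1+1$ and $x_1\mapsto x_1+x_2x_4$. The commutator of the last map with $x_4\mapsto x_4+f(x_2,x_3)$ is $x_1\mapsto x_1\pm x_2f$. By induction and symmetry, $\Gamma$ contains $e_f:x_1\mapsto x_1+f$ for every $f\in\mathbb F_p[x_2,x_3]$. It also contains $s_n:x_2\mapsto x_2+x_3^n$ for every $n$.

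Take $f=\prod_g(x_2+g(x_3))$, where $g$ runs over the polynomials over $\mathbb F_p$ of degree at most $n$. Then $e_f$ commutes with $s_0,\dots,s_n$ but not with $s_{n+1}$. So the finitely generated group $\Gamma$ is not equationally Noetherian.

## References

- [ADH] M. Aschenbrenner, L. van den Dries, J. van der Hoeven, *Asymptotic Differential Algebra and Model Theory of Transseries*, Princeton, 2017.
- [BB] S. Bigelow, R. Budney, The mapping class group of a genus two surface is linear, *Algebr. Geom. Topol.* 1 (2001).
- [BL] H. Bass, A. Lubotzky, Automorphisms of groups and of schemes of finite type, *Israel J. Math.* 44 (1983).
- [BMRe] G. Baumslag, A. Myasnikov, V. Remeslennikov, Algebraic geometry over groups I, *J. Algebra* 219 (1999).
- [BMRo] G. Baumslag, A. Myasnikov, V. Roman'kov, Two theorems about equationally Noetherian groups, *J. Algebra* 194 (1997).
- [Bo] B. Bowditch, Tight geodesics in the curve complex, *Invent. Math.* 171 (2008).
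- [CL] R. Cluckers, L. Lipshitz, Fields with analytic structure, *J. Eur. Math. Soc.* 13 (2011).
- [CS] M. Culler, P. Shalen, Varieties of group representations and splittings of 3-manifolds, *Ann. of Math.* 117 (1983).
- [Cu] M. Culler, Lifting representations to covering groups, *Adv. Math.* 59 (1986).
- [CX] S. Cantat, J. Xie, Algebraic actions of discrete groups: the $p$-adic method, *Acta Math.* 220 (2018).
- [DD] J. Denef, L. van den Dries, $p$-adic and real subanalytic sets, *Ann. of Math.* 128 (1988).
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
- [FP] E. Formanek, C. Procesi, The automorphism group of a free group is not linear, *J. Algebra* 149 (1992).
- [Fu] K. Fujiwara, The rates of growth in an acylindrically hyperbolic group, arXiv:2103.01430.
- [G1] D. Groves, Limit groups for relatively hyperbolic groups, I: The basic tools, *Algebr. Geom. Topol.* 9 (2009).
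- [G2] D. Groves, Limit groups for relatively hyperbolic groups, II: Makanin–Razborov diagrams, *Geom. Topol.* 9 (2005).
- [GH] D. Groves, M. Hull, Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families, *Trans. Amer. Math. Soc.* 372 (2019); arXiv:1704.03491.
- [GHL] D. Groves, M. Hull, H. Liang, Homomorphisms to 3-manifold groups, arXiv:2103.05095.
- [Gr] E. Grossman, On the residual finiteness of certain mapping class groups, *J. London Math. Soc.* (2) 9 (1974).
- [Ka] I. Kaplansky, Maximal fields with valuations, *Duke Math. J.* 9 (1942).
- [Ko] E. Kolchin, *Differential Algebra and Algebraic Groups*, Academic Press, 1973.
- [KV] M. Kudlinska, M. Valiunas, Free-by-cyclic groups are equationally Noetherian, arXiv:2407.08809.
- [Ma] J. Mangahas, A recipe for short-word pseudo-Anosovs, *Amer. J. Math.* 135 (2013).
- [MM] H. Masur, Y. Minsky, Geometry of the complex of curves I: Hyperbolicity, *Invent. Math.* 138 (1999).
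- [Oh] B. Ohana, On equational Noetherianity of colorable hierarchically hyperbolic groups, arXiv:2410.00977.
- [OH] A. Ould Houcine, Limit groups of equationally Noetherian groups, in *Geometric Group Theory*, Birkhäuser, 2007.
- [RW] C. Reinfeldt, R. Weidmann, Makanin–Razborov diagrams for hyperbolic groups, *Ann. Math. Blaise Pascal* 26 (2019).
- [Se] Z. Sela, Diophantine geometry over groups VII: The elementary theory of a hyperbolic group, *Proc. London Math. Soc.* 99 (2009).
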